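\documentclass[11pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\spin}{\mathbb{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sheaf}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Hur}{\mathcal{H}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\alt}{\mathfrak{A}}

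\begin{document}

\title{On the rationality of the moduli spaces of hexagonal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H45, Secondary 14H10, 14E08, 14D23}
\keywords{hexagonal curve, rationality, $E_8$, parahoric bundle, Hecke correspondence}

\begin{abstract}
The moduli space of hexagonal curves of genus $g\geq11$ is shown to be rational
whenever $g$ is not an odd multiple of $5$, and stably rational whenever $g\not\equiv25$ modulo $30$.
\end{abstract}

\maketitle


\section{Introduction}\label{sec:intro}

A smooth projective curve is \textit{hexagonal} if $6$ is the least degree of a map from it onto $\proj^1$.
This article concerns the birational type of the moduli space $\mathcal{M}^1_{g,6}$ of hexagonal curves of genus $g\geq11$.
In smaller gonality, rationality was established
for the hyperelliptic loci by Katsylo and Bogomolov \cite{Ka1}, \cite{B-K},
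for the trigonal loci by Shepherd-Barron \cite{SB} and Ma \cite{Ma1}, \cite{Ma2},
and for the tetragonal loci in genus $7$ \cite{B-B-C} and in about half of all genera \cite{Ma3}.
In gonality $6$, Geiss \cite{Ge} obtained unirationality for a finite list of genera, all at most $45$.
We prove the following.

\begin{maintheorem}
Let $g\geq11$.
The moduli space $\mathcal{M}^1_{g,6}$ is rational if $g\not\equiv5\;(10)$,
and stably rational if $g\not\equiv25\;(30)$.
\end{maintheorem}

Thus rationality holds in every even genus $\geq12$ and in every odd genus $\geq11$ prime to $5$.
On completing the trigonal case, Ma \cite{Ma2} asked for rational loci of larger dimension in $\mathcal{M}_g$.
The hexagonal locus has dimension $2g+7$, against $2g+1$ for the trigonal and $2g+3$ for the tetragonal one.
One would like to have rationality for all $g\geq11$, and we fall short of this:
it is left open for the odd multiples of $5$, and for $g\equiv25\;(30)$ so is stable rationality.

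Put $e=g+5$, and let $\Hur_e$ be the moduli space of connected covers $C\to Q$ of degree $6$
with $2e$ simple branch points, where $Q$ is an unparametrized smooth rational curve.
It is irreducible of dimension $2e-3$.
For $g\geq11$ a general hexagonal curve has only one $g^1_6$ (\cite{A-C}), so that
\begin{equation*}
\mathcal{M}^1_{g,6}\sim\Hur_{g+5}.
\end{equation*}
What we actually prove is therefore this.

\begin{theorem}\label{main}
Let $e\geq16$. Then $\Hur_e$ is rational if $10\nmid e$, and stably rational if $30\nmid e$.
\end{theorem}

We start from Borovik's icosahedral subgroup of $E_8$, whose centralizer is $\sym_6$ (\cite{Bo}, \cite{C-G}).
It lets us view a sextic cover of $Q$ as a map from $Q$ to a stack of $E_8$-bundles on $\proj^1$
with parahoric structure at three points.
When the Tschirnhausen bundle of the cover is unstable,
its Harder--Narasimhan filtration changes one of the parahoric structures in a canonical way.
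After a few such changes the target becomes the stack of quadric surfaces,
and $\Hur_e$ gets related to a linear quotient
\begin{equation*}
\proj(S^2\C^4\otimes V_d)/\PGL_4\times\PGL_2,
\end{equation*}
where $V_d$ is the space of binary forms of degree $d$.

The main difficulty lies in odd genus.
There the curve $Q$ over the function field of $\Hur_e$ is a conic that we cannot assume to have a point,
and the fibers of our correspondences are twisted homogeneous spaces.
We choose the correspondences so that the twisting is governed by
Brauer classes and by quadratic forms in ten variables, all split by $Q$.
Such forms are isotropic enough to make the fibers rational.

Several ideas are borrowed.
Hecke lines go back to Narasimhan and Ramanan \cite{N-R},
modification along a Harder--Narasimhan filtration to Langton \cite{La},
and the use of Hecke correspondences and Brauer classes in rationality questions to King and Schofield \cite{K-S}.
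A link between algebras of length $6$ and the spinor tenfold, which reappears in \S\ref{ssec:octa},
was found by Ranestad and Schreyer \cite{R-S}.

Parahoric bundles and the method of Hecke correspondence are set up in \S\ref{sec:parahoric}.
Three of the stacks are identified in \S\ref{sec:polyhedral}.
In \S\ref{sec:stable} we study the bases and the fibers of our correspondences,
and in \S\ref{sec:proof} we assemble them into a proof of Theorem \ref{main}.

The ground field is $\C$, all fields contain it, and $\proj V$ consists of the lines in $V$.
An open substack is \textit{big} if its complement has codimension $\geq2$.
An irreducible stack, or a group action, is \textit{almost free} if the generic stabilizer is trivial.
An almost free stack is birational to a variety, and we treat it as one.
For example, $\Hur_e$ is almost free for $e\geq5$, because its branch points are general.


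\section{Parahoric bundles}\label{sec:parahoric}

\subsection{Parahoric bundles and Hecke lines}\label{ssec:parahoric}

Let $G$ be the simple group of type $E_8$, with Lie algebra $\mathfrak{g}$.
We name the nodes of its affine Dynkin diagram $\Omega$ after their marks:
\begin{equation*}
\begin{array}{ccccccccccccccc}
1&-&2&-&3&-&4&-&5&-&6&-&4'&-&2'\\
 & & & & & & & & & &|& & & & \\
 & & & & & & & & & &3'& & & &
\end{array}
\end{equation*}
If $a_i$ is the mark of $i$ and $\alpha_i$ the corresponding root of $G$, then $\sum a_i\alpha_i=0$ and $\sum a_i=30$.
A non-empty subset $I\subset\Omega$ determines a parahoric subgroup of $G(\C((s)))$,
whose reductive quotient $L_I$ has Dynkin diagram $\Omega\setminus I$.
The derived group of $L_I$ is simply connected if the marks in $I$ are coprime.
For a single node $i$, the group $L_i$ is the centralizer of an element of order $a_i$:
\begin{equation*}
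\begin{array}{c|ccccccc}
i & 2' & 3' & 3 & 4 & 4' & 5 & 6\\ \hline
L_i & D_8 & A_8 & A_2E_6 & A_3D_5 & A_7A_1 & A_4A_4 & A_5A_2A_1\\
\dim L_i & 120 & 80 & 86 & 60 & 66 & 48 & 46
\end{array}
\end{equation*}
Listing Kac coordinates, one sees that for $i=2',3',3,4,5$ the conjugacy class of this element is determined by
its order and the dimension of its centralizer,
and that $120,80,48$ are the least dimensions possible for the orders $2,3,5$.

Let $\X(I_0,I_1,I_\infty)$ be the stack of torsors under the Bruhat--Tits group scheme on $\proj^1$
which has these parahoric types at $0,1,\infty$ and equals $G$ elsewhere.
It is smooth and irreducible, of dimension $124-\frac12\sum_p\dim L_{I_p}$,
and its Picard group is $\Z$ when each $I_p$ is a single node (\cite{He}, Proposition 1 and Theorems 2, 3).
We abbreviate
\begin{equation*}
\X_I=\X(2',3',I),
\end{equation*}
and write $\X_{4,5}$ for $\X_{\{4,5\}}$, and so on.
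The fiber of the universal torsor at $p\in\{0,1,\infty\}$ gives an $L_{I_p}$-torsor on the stack,
the \textit{Levi torsor at $p$}.
For $I\subset J$, the map $\X_J\to\X_I$ is the flag bundle of the Levi torsor at $\infty$ with marked nodes $J\setminus I$.
It does not affect the Levi torsors at $0$ and $1$.

Let $\Gamma\subset\PGL_2$ be the tetrahedral, octahedral or icosahedral group,
so that $\proj^1\to\proj^1/\Gamma$ has ramification indices $2,3,a$ over $0,1,\infty$, with $a=3,4$ or $5$.
If $a_i=a$, then $\X_i$ is the stack of $\Gamma$-equivariant $G$-bundles on $\proj^1$
whose isotropy groups act on the fibers with centralizers $L_{2'},L_{3'},L_i$.
This is the equivalence of \cite{B-S}.
It is constructed locally at the branch points, so the genus of the base plays no role.
A homomorphism $\Gamma\to G$ of this local type makes the trivial bundle equivariant.
Since $H^1(\sheaf_{\proj^1})=0$, this bundle is an open point of $\X_i$,
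and its stabilizer is the centralizer of $\Gamma$, a reductive group.
If $\X_i$ has an open point, its rational functions are constant.
Its prime divisors are then independent in $\Pic\,\X_i=\Z$, so there is at most one.

The \textit{Hecke lines} $\ell_i$ are the fibers of the $\proj^1$-bundle $\X_\Omega\to\X_{\Omega\setminus i}$,
and also their images in any $\X_I$.
Each root $\alpha$ gives a line bundle on $\X_\Omega$, of degree $\langle\alpha,\alpha_i^\vee\rangle$ on $\ell_i$.
On $\X_\Omega$, the relative tangent bundle of $\X_J\to\X_I$ is filtered by
the line bundles of those positive roots of $L_I$ that are not roots of $L_J$.
The cycle $\sum a_i\ell_i$ has degree $0$ on all these line bundles, and degree $60$ on $-K_{\X_\Omega}$.
As $\ell_j$ is contracted in $\X_i$ for $j\ne i$, we get
\begin{equation}\label{eqn:Hecke degree}
-K_{\X_i}\cdot\ell_i=60/a_i.
\end{equation}
The same definition and formula apply at $0$ and $1$, whatever the types at the other two points.


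\subsection{The method of Hecke correspondence}\label{ssec:method}

Let $\X$ be one of the above stacks. Its tangent complex $T_\X$ sits in degrees $-1$ and $0$.
A map $f\colon Q\to\X$ from a smooth conic is \textit{free} if $H^1(Q,f^*T_\X(-1))=0$.
For example, Hecke lines are free.
The pairs $(Q,f)$ with $f$ free form a smooth stack $\R(\X)$, of dimension
\begin{equation*}
-K_\X\cdot f+\dim\X-3.
\end{equation*}
The evaluation map on its universal conic is smooth.
Hence a general member of any component lies in a given big open substack,
meets a given dense open substack, and is transverse to a given prime divisor.
We move between the stacks $\R(\X)$ as follows.

\begin{lemma}\label{move}
Let $\pi\colon\X'\to\X$ be a flag bundle, $f'\colon Q\to\X'$ a map, $f=\pi\circ f'$, and $N=f'^*T_\pi$.

(i) If $f'$ is free, so is $f$. The converse holds if $N$ is globally generated.

(ii) If $f'$ is free and $H^1(N)=0$, then $\R(\X')\to\R(\X)$ is smooth at $f'$.

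(iii) If moreover $N\simeq\sheaf(-1)^{\oplus n}$, and the fiber of $\pi$ is a product of Grassmannians or a spinor variety,
then this map is an open immersion near $f'$.
\end{lemma}

\begin{proof}
The triangle $N\to f'^*T_{\X'}\to f^*T_\X$ gives (i) and (ii), and shows that the map is \'etale in (iii).
In that case the subbundles defining $f'$ and their quotients are semistable, and the former have the larger slope.
So $f'$ is recovered from $f$ as a Harder--Narasimhan filtration.
\end{proof}

Let $Q$ be a conic over a field $K$, with quaternion algebra $D$, norm form $N_D$ and Brauer class $[Q]$.
A geometrically trivial torsor on $Q$ is the pullback of a torsor over $K$.
For this reason the fibers of $\R(\X')\to\R(\X)$ will be twisted forms of homogeneous spaces.
We treat them with the following standard facts (\cite{Am}, \cite{KMRT}, \cite{Lam}).

\begin{itemize}
\item[(T1)] A twisted flag variety with a $K$-point is rational.
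A reduction of the trivial torsor to a parabolic subgroup is trivial.
\item[(T2)] The Brauer classes split by the function field of a Severi--Brauer variety $\Pi$ are the multiples of $[\Pi]$.
Hence the Grassmannian $\Gr(r,n)$ twisted by a $\PGL_n$-torsor that splits over $K(Q)$ is rational if $r$ is even or $n$ is odd.
\item[(T3)] Let $\Lin(Q,\Pi)$ be the variety of isomorphisms from $Q$ onto lines in $\Pi$.
It is open in a Severi--Brauer variety of dimension $2\dim\Pi+1$ and class $[\Pi]+[Q]$.
Replacing $\Pi$ by its dual gives the dual Severi--Brauer variety,
which is birational to the first by a twisted standard Cremona transformation.
\item[(T4)] An anisotropic quadratic form that becomes hyperbolic over $K(Q)$ is divisible by $N_D$.
So if $q$ has dimension $10$ and becomes hyperbolic over $K(Q)$, then
$q\simeq\lambda N_D\perp\mu N_D\perp\mathbb{H}$ when its Clifford invariant is $0$,
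and $q$ has Witt index $\geq3$ when its Clifford invariant is $[Q]$.
Here $\mathbb{H}$ is the hyperbolic plane.
\end{itemize}

To use these facts we need almost free bases. Twice they will come from the next lemma.

\begin{lemma}\label{duality}
Let $A$ be a reductive subgroup, not necessarily connected, of an adjoint group $H$.
If $A$ acts almost freely on a flag variety of $H$, it does so on the flag variety of the opposite type.
\end{lemma}

\begin{proof}
Take a compact form of $H$ containing a maximal compact subgroup of $A$.
Complex conjugation with respect to it preserves $A$ and sends each parabolic subgroup to an opposite one.
\end{proof}


\section{Three polyhedral stacks}\label{sec:polyhedral}

Under the subgroup $(\SL_2\times E_7)/\{\pm1\}$ of $G$ we have
$\mathfrak{g}=\mathfrak{e}_7\oplus(V_1\otimes\mathbf{56})\oplus V_2$.
Let $\tilde\Gamma\subset\SL_2$ be the double cover of $\Gamma$.
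Take a homomorphism $\rho\colon\tilde\Gamma\to E_7$ with $\rho(-1)=-1$,
and a $\tilde\Gamma$-linearized line bundle $M$ on which $-1$ acts by $-1$.
Then $M\oplus M^{-1}$ and $\rho$ induce a $\Gamma$-equivariant $G$-bundle $\mathcal{E}(M,\rho)$, with adjoint bundle
\begin{equation}\label{eqn:adjoint}
M^2\oplus(\mathbf{56}\otimes M)\oplus(\mathfrak{e}_7\oplus\C)\otimes\sheaf\oplus(\mathbf{56}\otimes M^{-1})\oplus M^{-2}.
\end{equation}

\subsection{The tetrahedral stacks}\label{ssec:tetra}

Let $\mathfrak{a}$ be the space of ternary cubic forms, as a representation of $\PGL_3$,
and let $\Gm$ act on it by scalars. Put $H_3=(\PGL_3\times\Gm)\ltimes\mathfrak{a}$.

\begin{proposition}\label{tetra}
(1) $\X_3$ has a big open substack $BH_3$.
On it, the $A_2$-factor of the Levi torsor at $\infty$ is given by the projection $H_3\to\PGL_3$.

(2) $\X_{3'}$ contains a prime divisor, and $\X_{6,3'}$ has finite generic stabilizer.
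\end{proposition}

\begin{proof}
The adjoint group of type $E_7$ contains a subgroup $(2^2\times\mathrm{PSO}_8).\sym_3$,
where $\sym_3$ acts faithfully on $2^2$ and by graph automorphisms on $\mathrm{PSO}_8$ (\cite{CLSS}, \cite{L-S}).
In the simply connected group, $2^2$ lifts to a quaternion group with centralizer $\{\pm1\}\times\mathrm{PSO}_8$.
Restriction through $\mathrm{SO}_8\subset\SL_8$ gives
\begin{equation*}
\mathbf{56}=V_1\otimes\mathfrak{so}_8,\qquad
\mathfrak{e}_7=\mathfrak{so}_8\oplus\mathbf{35}\oplus\mathbf{35}'\oplus\mathbf{35}''.
\end{equation*}
The last three summands are the traceless symmetric squares of the $8$-dimensional representations,
and the quaternion group acts on them by its three non-trivial characters.
Adjoin to it an element $\sigma$ of order $3$ inducing the triality with fixed group $\PGL_3$.
This gives a homomorphism $\rho$ from the binary tetrahedral group.
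For a cubic character $\chi$ we have
$\mathfrak{so}_8=\mathfrak{sl}_3\oplus(\mathfrak{a}\otimes\chi^{-1})\oplus(\mathfrak{a}^\vee\otimes\chi)$,
and the formula for $\mathbf{56}$ remains valid by self-duality.
The traces on $(\mathfrak{e}_7,\mathbf{56})$ are $(-2,2)$ for $\sigma$ and $(-7,0)$ for elements of order $4$.
Note also that the centralizer of $\mathfrak{sl}_3$ in $\mathfrak{g}$ is $V_2$.

(1) Let $M=\sheaf(1)\otimes\chi$.
At one fixed point $\sigma$ acts on $M$ trivially, and at the other by a primitive cube root of unity.
Its traces on \eqref{eqn:adjoint} there are $5$ and $-4$, while the involutions of $\Gamma$ have trace $-8$.
The centralizers thus have dimensions $86,80,120$, and $\mathcal{E}(M,\rho)$ is a point of $\X_3$.
It is open, because the only $H^1$ in \eqref{eqn:adjoint} is $H^1(M^{-2})=\chi^{-2}$, which has no invariants.
The invariants in $H^0(\mathbf{56}\otimes M)$ and $H^0(M^2)$ are $\mathfrak{a}$ and $0$, so its stabilizer is $H_3$.
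The surjection $\Z=\Pic\,\X_3\to\Pic\,BH_3=\Z$ is injective, so no divisor lies in the complement.
Finally, $\PGL_3$ cannot centralize the $A_2$-factor of $L_3$, and hence maps onto its adjoint group.

(2) The inclusion $\tilde\Gamma\subset\SL_2$ and $\rho$ give a homomorphism $\Gamma\to G$ with traces $-8,-4,-4$,
that is, an open point of $\X_{3'}$.
The Lie algebra $\mathfrak{h}=\mathfrak{g}^\Gamma$ of its stabilizer is reductive,
and is the sum of two adjoint representations of $\mathfrak{sl}_3$.
So $\mathfrak{h}\simeq\mathfrak{sl}_3\oplus\mathfrak{sl}_3$.
The open point has finite Picard group, whence a divisor in its complement.
The centralizer of $\mathfrak{h}$ in $\mathfrak{g}$ is a proper $\Gamma$-submodule of $V_2$, hence zero.
Therefore $\mathfrak{h}\subset\mathfrak{sl}_9$ acts irreducibly, as on $\C^3\otimes\C^3$.
The fiber of $\X_{6,3'}\to\X_{3'}$ is $\Gr(3,\C^3\otimes\C^3)$,
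and it is classical that a general net of $3\times3$ matrices has finite stabilizer in $\SL_3\times\SL_3$.
\end{proof}


\subsection{The icosahedral stack}\label{ssec:icosa}

Let $\mathcal{S}$ be the stack of algebras $R$ of rank $6$ that are geometrically $\C^6$ or $\C[\epsilon]/(\epsilon^2)\times\C^4$.
Let $\Delta\subset\mathcal{S}$ be the discriminant divisor, $E=(R/\sheaf)^\vee$ the Tschirnhausen bundle, and $\lambda=c_1(E)$.
Let $h$ be the hyperplane class of $\proj E$.

\begin{proposition}\label{icosa}
$\mathcal{S}$ is a big open substack of $\X_5$, and over it $\X_{4,5}=\proj E$.
We have $\lambda\cdot\ell_5=6$ and $h\cdot\ell_5=-2$.
\end{proposition}

\begin{proof}
By Borovik \cite{Bo}, $G$ has a subgroup $\Gamma\simeq\alt_5$ whose centralizer is $\sym_6$.\footnote{One
can also deduce this from \cite{C-G}, where $(\alt_5\times\sym_6){:}2$ is shown to lie in no proper closed subgroup of positive dimension.
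The centralizer of $\alt_5$ is then finite.
By the next paragraph its elements have semisimple centralizers, hence order $\leq6$,
and it embeds in $\PGL_5\times\PGL_5$ with $\sym_6$ irreducible in both factors.
Brauer's list of the finite primitive subgroups of $\PGL_5$ then leaves only $\sym_6$.}
The dimensions of the centralizers of its elements of orders $2,3,5$ add up to $248$ (\cite{Lu}, Lemma 1.3),
so these centralizers are $L_{2'},L_{3'},L_5$.

The subgroup $\sym_6$ of $L_5=(\SL_5\times\SL_5)/\mu_5$ lifts to $\SL_5\times\SL_5$.
This gives two representations $V,V'$ of $\sym_6$ with trivial determinant, and
\begin{equation*}
\mathfrak{g}\simeq\mathfrak{sl}(V)\oplus\mathfrak{sl}(V')\oplus(V\otimes\wedge^2V')^{\oplus2}\oplus(\wedge^2V\otimes V')^{\oplus2}.
\end{equation*}
Every element of $\sym_6$ has a semisimple centralizer, for otherwise $\Gamma$ would centralize a torus.
So an element of order $3$ has trace $5$ or $-4$ on $\mathfrak{g}$.
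If $x,y\in\{5,2,-1\}$ are its traces on $V,V'$, that trace is $x^2+y^2-2+xy(x+y-2)$.
This leaves $(x,y)=(2,-1)$, $(-1,2)$ or $(-1,-1)$.
Consequently one representation, say $V$, is the standard one tensored with the sign,
and $V'$ is its twist by the outer automorphism.
A transposition $\tau$ has traces $-3,1$ on $V,V'$, hence $24$ on $\mathfrak{g}$.
So its centralizer is $(\SL_2\times E_7)/\{\pm1\}$.
As $\Gamma$ does not centralize $\SL_2$, it embeds in $\PGL_2$.
We let it act on $\proj^1$ in this way, and write $\rho\colon\tilde\Gamma\to E_7$ for the other component.
The trivial bundle is an open point $B\sym_6$ of $\X_5$.

By \eqref{eqn:adjoint} and $\mathfrak{g}^\Gamma=0$, the point $\mathcal{E}(\sheaf(1),\rho)$ of $\X_5$ has
stabilizer $\Gm\times\sym_4$, where $-1\in\Gm$ is $\tau$, and has tangent space $H^1(\sheaf(-2))=\C$.
The extensions of $\sheaf(1)$ by $\sheaf(-1)$ thus define an \'etale map
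\begin{equation}\label{eqn:chart}
[\A^1/\Gm]\times B\sym_4\to\X_5,
\end{equation}
where $\Gm$ acts with weight $2$.
It is an isomorphism over the image of the origin.
Elsewhere it is $B(\langle\tau\rangle\times\sym_4)\to B\sym_6$, since the non-split extension is $V_1\otimes\sheaf$.
Products of a quadratic algebra and an \'etale quartic algebra give a chart of $\mathcal{S}$ with exactly these properties.
Such Nisnevich squares are pushouts (\cite{Ry}), so $\mathcal{S}$ is isomorphic to the image of \eqref{eqn:chart}.
It is big because $\X_5$ has at most one prime divisor.

On the chart, the Levi torsor at $\infty$ is induced by $\Gm\times\sym_4\to L_5$.
The only roots of $\Gm$-weight $\pm2$ are those of $\SL_2$, and they are not roots of $L_5$.
So $\Gm$ has two consecutive weights on $V$, with multiplicities $1$ and $4$, those of the eigenvalues of $\tau$.
The two possible orders of the weights give $E$ and $E^\vee$.
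Hence $\proj E=\X_{j,5}$ over $\mathcal{S}$ for one of the end nodes $j=1,2',3',4$ of $L_5$.

The chart shows that $-K_{\mathcal{S}}=\Delta=2\lambda$, so $\lambda\cdot\ell_5=6$ by \eqref{eqn:Hecke degree}.
The relative anticanonical class $5h+\lambda$ of $\proj E$ therefore has degree $\equiv1\;(5)$ on $\ell_5$.
Summing over roots, we find that this degree is $-1,-2,-3,-4$ for $j=1,2',3',4$ respectively.
Thus $j=4$ and $h\cdot\ell_5=-2$.
\end{proof}

A vector bundle on $\proj^1$ is \textit{balanced} if the degrees of its summands differ by at most $1$.

\begin{corollary}\label{recognize}
Let $e\geq5$. A component of $\R(\X_5)$ of dimension $2e-3$ on which $f^*E$ is generically balanced is birational to $\Hur_e$.
\end{corollary}

\begin{proof}
Its general member lies in $\mathcal{S}$ and meets $\Delta$ transversally at $2e$ points, so it is a smooth simply branched cover.
The cover is connected because $H^0(f^*E^\vee)=0$.
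Such covers form an irreducible open substack of $\R(\X_5)$.
\end{proof}


\subsection{The octahedral stack}\label{ssec:octa}

The fiber of $\X_{4,5}\to\X_4$ is the spinor tenfold $\spin\subset\proj^{15}$.
Let $\mathcal{Q}=[\proj^9/\PGL_4]$ be the stack of quadric surfaces in $\proj^3$.

\begin{proposition}\label{octa}
$\X_4$ and $\mathcal{Q}$ have isomorphic big open substacks.
The $\PGL_4$-torsor on $\mathcal{Q}$ corresponds to the $A_3$-factor of the Levi torsor at $\infty$.
\end{proposition}

\begin{proof}
The nilpotent class $E_8(a_7)$ gives a subgroup $\PGL_2\subset G$,
whose maximal torus grades $\mathfrak{g}$ by the coefficient of $\alpha_5$ (\cite{Ca}).
The pieces of degrees $0,\dots,5$ have dimensions $40,40,30,20,10,4$.
So its elements of orders $2,3,4$ have centralizers of dimensions $120,80,60$,
and its octahedral subgroup gives an open point of $\X_4$.
The stabilizer $H_4$ is reductive of dimension $-\dim\X_4=6$.
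Since $[\spin/H_4]$ and $[\proj^4/\sym_6]$ are both open in $\X_{4,5}$, the action of $H_4$ on $\spin$ is almost free.

A point of $\proj E$ is an algebra $R$ with a linear form $\phi$, up to scalar, such that $\phi(1)=0$.
Let $F=\mathrm{Ker}(\phi)/\sheaf$.
On $F$ we have the quadratic form $\phi(u^2)$ and, modulo its multiples, the cubic form $\phi(u^3)$.
Both take values in $\sheaf(h)$.
For $R=\C^6$ the discriminant of $\phi(u^2)$ is $\prod\phi_i$,
and it is non-zero for a general $\phi$ over $\Delta$.
So it defines a prime divisor of degree $6$ on $\ell_4$.
The cubic form is generically non-zero, by Vandermonde's determinant.

Restrict all this to the big open subset of $\spin$ lying over $\mathcal{S}$.
There $\proj F$ is trivial, being the $A_3$-factor of the Levi torsor.
By Proposition \ref{icosa}, $\sheaf(h)=\sheaf(-2)$ and $\det F^\vee=\sheaf(\lambda+h)=\sheaf(4)$.
Hence $F^\vee\simeq\sheaf(1)^{\oplus4}$.
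It follows that $\phi(u^2)$ is constant.
It defines a smooth $H_4$-invariant quadric $\Sigma\subset\proj^3$, and thus a homomorphism $H_4\to\mathrm{Aut}\,\Sigma$.
Likewise $\phi(u^3)$ is linear on $\spin$, and gives a non-zero, projectively equivariant map
\begin{equation}\label{eqn:cubic}
H^0(\sheaf_\Sigma(3,3))^\vee\to H^0(\sheaf_\spin(1))
\end{equation}
between spaces of dimension $16$.

The kernel of $H_4\to\mathrm{Aut}\,\Sigma$ fixes a general point of $\X_{3,4}$ and acts trivially on its $A_2$-factor.
By Proposition \ref{tetra} it embeds in $\Gm\ltimes\mathfrak{a}$.
Being reductive, it has dimension $\leq1$.
The image is then reductive of dimension $\geq5$, so it contains $\PGL_2\times\PGL_2$.
By irreducibility, \eqref{eqn:cubic} is an isomorphism.
Therefore the kernel acts trivially on $\spin$, and is trivial.
The image also exchanges the rulings of $\Sigma$, because the discriminant has a simple zero.
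So $H_4=\mathrm{Aut}\,\Sigma$.

We obtain a birational map $\psi\colon\X_4\dashrightarrow\mathcal{Q}$.
It is a rational section of a $\proj^9$-bundle, so it is defined in codimension one.
The discriminant vanishes simply along the unique prime divisor $\mathcal{D}$ of $\X_4$.
As the quadric cones form a single orbit, $\psi$ is smooth at the generic point of $\mathcal{D}$.
There its relative tangent complex is a map between vector bundles of equal rank, invertible outside $\mathcal{D}$.
The determinant of this map is a section of $-K_{\X_4}+\psi^*K_{\mathcal{Q}}$,
which has degree $15-\frac{10}{4}\cdot6=0$ on $\ell_4$.
So it does not vanish on $\mathcal{D}$, and $\psi$ is \'etale in codimension one.
It is representable there, because its relative inertia is \'etale, separated and generically trivial.
Finally, $\mathcal{D}$ is irreducible and the stabilizer of a quadric cone is connected.
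Hence $\psi$ is an isomorphism over the cones too.
\end{proof}

\begin{corollary}\label{split}
Let $x$ be a point of $\X_I$ over a field $k$. All three Levi torsors of $x$ are trivial in each of the following cases.

(a) $3\in I$, the marks in $I$ are coprime, and $x$ lies over $BH_3\subset\X_3$.

(b) $I=\{4\}$, $x$ lies in the open point, and its $\PGL_4$-torsor is trivial.

(c) $I=\{5\}$, and $x$ lies in $B\sym_6$.
\end{corollary}

\begin{proof}
In (a), the $L_I$-torsor comes from the simply connected derived group by Hilbert's Theorem 90.
So the $\PGL_3$-torsor is trivial, and then so is the $H_3$-torsor. Now use (T1).
In (b) and (c), the fiber of $\X_{3,4}$, respectively $\X_{3,5}$, over $x$ is a split Grassmannian.
A general $k$-point of it satisfies (a).
\end{proof}


\section{Some stable rationality}\label{sec:stable}

From now on $d$ is an integer with $d=0$ or $d\geq2$.
We say that $X$ is \textit{stably rational of level $n$} when $X\times\A^n$ is rational.

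\begin{proposition}\label{base}
The stack
\begin{equation*}
[\proj(S^2(\C^4)^\vee\otimes V_d)/\PGL_4\times\PGL_2]
\end{equation*}
is birational to a component of $\R(\X_4)$, and is almost free if $d\geq2$.
On a general member, the Levi torsor at $\infty$ is trivial.
So is the one at $0$ if $2\mid d$, and the one at $1$ if $3\mid d$.
\end{proposition}

\begin{proof}
This stack generically parametrizes the maps to $\mathcal{Q}$ with trivial $\PGL_4$-torsor and anticanonical degree $10d$.
By Proposition \ref{octa} it gives the only component of $\R(\X_4)$ containing such maps.

For $d=0$ the maps are constant. For $d\geq2$ write $d=2a+3b$ with $a,b\geq0$.
Form a chain of $a$ Hecke lines at $1$ and $b$ Hecke lines at $0$, glued at the open point.
By \eqref{eqn:Hecke degree} it has anticanonical degree $20a+30b=10d$.
Its components are free, so it deforms to a free map from a smooth conic.
The Levi torsor at $\infty$ is trivial on the chain, and stays trivial because $H^1(\sheaf)=0$.
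The choices $b=0$ and $a=0$ give the assertions at $0$ and $1$.

The discriminant of a general member is a general binary form of degree $4d$.
So for $d\geq2$ an automorphism acts trivially on $Q$, and fixes three general quadrics up to a common scalar.
It is therefore trivial.
\end{proof}

Let $\R_4$ be a dense open substack of this component with trivial Levi torsor at $\infty$.
Constant sections of the full flag bundle form an irreducible open substack $\R_\Omega$ of $\R(\X_\Omega)$.
Let $\R_I$ be its image in $\R(\X_I)$, which is open by Lemma \ref{move}.
Its members have trivial Levi torsor at $\infty$.
For $I\subset J$ the map $\R_J\to\R_I$ is birationally the flag bundle of that torsor, and
\begin{equation*}
\dim\R_I=10d+21-\tfrac12\dim L_I.
\end{equation*}
We shrink these stacks freely. In particular, Corollary \ref{split} can be applied at the generic point of $Q$.

A $K$-point of $\R_4$ gives a conic $Q$, a twisted form $\Pi$ of $\proj^3$, and a twisted form of $\spin\subset\proj^{15}$.
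The tensor product of a $4$-dimensional and a half-spin representation occurs in $\mathfrak{g}$ as a representation of $L_4$.
So this $\proj^{15}$ has Brauer class $\pm[\Pi]$, and the $10$-dimensional representation has class $2[\Pi]$.
If $2[\Pi]=0$, the $D_5$-factor is thus given by a quadratic form of dimension $10$ with Clifford invariant $[\Pi]$.
Let $\mathcal{P}\to\R_4$ be the stack with fibers $\Lin(Q,\Pi)$.

\begin{lemma}\label{stable basic}
For $d\geq2$, the stacks $\R_{1,4}$ and $\R_{3,4}$ are stably rational of level $12$, and $\mathcal{P}$ is rational.
For $d=0$, there are vector bundles of rank $15$ on $\R_{1,4}$ and of rank $7$ on $\mathcal{P}$
whose total spaces are almost free and rational.
\end{lemma}

\begin{proof}
Let $d\geq2$.
The stabilizer in $\PGL_4$ of a point or a plane is a rational group of dimension $12$, with no non-trivial torsors over fields.
Hence
\begin{equation}\label{eqn:level 12}
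\R_{1,4}\times\A^{12}\sim\proj(V_d^{\oplus10})/\PGL_2\sim\R_{3,4}\times\A^{12},
\end{equation}
and the middle term is rational by Katsylo \cite{Ka2}.

On $\mathcal{P}$, use the parametrized line to write $\C^4=V_1\oplus U$,
and split the quadratic form accordingly into $q_{11},q_{12},q_{22}$.
The component $q_{11}$ maps $\mathcal{P}$ to $\proj(V_2\otimes V_d)/\PGL_2$, which is almost free, and rational by \cite{Ka2}.
Fix $q_{11}$.
The remaining group $\GL(U)\ltimes\Hom(U,V_1)$ acts almost freely on the space $\Hom(U,V_1^\vee\otimes V_d)$ of all $q_{12}$.
The quotient is $\Gr(2,(V_1^\vee\otimes V_d)/q_{11}(V_1))$, whose twisted form is rational by (T2).
Over it, $q_{22}$ gives an affine bundle.

Let $d=0$. Then $\R_{1,4}\sim B(\mathrm{O}_3\times\PGL_2)$, and we take the representation $(\C^3)^{\oplus3}\oplus V_2^{\oplus2}$.
It is almost free, and the entries of the two Gram matrices are coordinates on the quotient.
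On $\mathcal{P}$ we may take $U=V_1^\perp$, and we use the bundle $\Hom(V_1,U)\oplus V_2$.
Its total space is birational to $(\proj(V_2^{\oplus2})\times V_2)/\PGL_2$.
This is almost free, and birational to $(\proj^5/\Gm)\times\A^1$.
\end{proof}

\begin{proposition}\label{stable II}
For $d\geq2$, the stack $\R_{3,2'}$ is almost free and stably rational of level $12$.
\end{proposition}

\begin{proof}
By Proposition \ref{tetra}, a general member of $\R_3$ is an $H_3$-torsor on $Q$ with trivial $\PGL_3$-part.
Its anticanonical degree is $10d$, so it is given by a class in $\mathfrak{a}\otimes H^1(\sheaf(-d))$.
Thus $\R_3\sim[\proj(\mathfrak{a}\otimes V_{d-2})/\PGL_3\times\PGL_2]$.
For $d\geq3$ the generic stabilizer $A$ is finite,
since it preserves a family of plane cubics with $12(d-2)$ singular members.
For $d=2$ it is the product of a finite group and $\PGL_2$.
In both cases $A$ is reductive.
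The fibers of $\R_{3,4}$ and $\R_{3,2'}$ over $\R_3$ are flag varieties of $E_6$ of opposite types.
As $\R_{3,4}$ is almost free, so is $\R_{3,2'}$ by Lemma \ref{duality}.

The generic fibers of $\R_{3,4,2'}$ over $\R_{3,4}$ and over $\R_{3,2'}$ are the quadrics of two forms of dimension $10$.
These forms come from $\mathrm{Spin}_{10}$-torsors, and are hyperbolic over the function field of $Q$ by Corollary \ref{split} (a).
By (T4) they are isotropic.
So $\R_{3,2'}\times\A^8\sim\R_{3,4}\times\A^8$, and Lemma \ref{stable basic} applies.
\end{proof}

We turn to the fibers.
Let $(W,q)$ be a quadratic space of dimension $10$, and $\OG(2,W)$ the variety of its isotropic planes.
A \textit{root curve} is a map $Q\to\OG(2,W)$ which identifies $Q$ with a ruling of a smooth quadric surface $\proj^3\cap\{q=0\}$.
Geometrically, root curves are the conjugates of the orbit of the base point under the $\SL_2$ of the highest root $\beta$.
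On the constant lift of such a curve to the full flag variety,
the line bundle of a root $\alpha$ has degree $\langle\alpha,\beta^\vee\rangle$.
The pullback of the tangent bundle is $\sheaf(2)\oplus\sheaf(1)^{\oplus12}$.
Root curves depend on $24+3=27$ parameters, so they form an open set in the space of maps.

\begin{proposition}\label{root curves}
Let $Q$ and $q$ be defined over $K$.
If $q$ has trivial Clifford invariant and becomes hyperbolic over $K(Q)$, the variety of root curves is rational over $K$.
\end{proposition}

\begin{proof}
The conic $Q$ parametrizes the $2$-dimensional right ideals of $D$, which form a ruling of $\{N_D=0\}$.
So root curves are the linear maps $\varphi\colon D\to W$ with $q\circ\varphi=\nu N_D$ for some $\nu\ne0$,
modulo right multiplication by $D^\times$.
By (T4) we can write $q=xy+q_8$,
where $(W_8,q_8)$ is similar to a $3$-fold Pfister form $\pi$ containing $N_D$.
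Write $\varphi=(x,y,\varphi_8)$ accordingly.
As $D^\times$ has a free open orbit on $D^\vee$, we may normalize $x$ to be the reduced trace.
Let $D_0$ be its kernel.
The equation $xy+q_8\circ\varphi_8=\nu N_D$ has a solution $y$, which is then unique,
exactly when $q_8\circ\varphi_8=\nu N_D$ on $D_0$.
The vector $\varphi_8(1)$ is arbitrary.

It remains to choose the images of an orthogonal basis $\mathbf{i},\mathbf{j},\mathbf{k}$ of $D_0$.
Let $v=\varphi_8(\mathbf{i})$ be the generic vector of $W_8$. It determines $\nu=q_8(v)/N_D(\mathbf{i})$.
The non-zero values of a Pfister form are similarity factors of it, so $q_8\simeq\nu\pi$ over $K(v)$.
By Witt cancellation, the smooth affine quadrics on which $\varphi_8(\mathbf{j})$ and then $\varphi_8(\mathbf{k})$ must lie have rational points.
Hence they are rational.
\end{proof}

\begin{proposition}\label{lines}
For a $K$-point of $\R_4$, let $\Lin(Q,\spin)$ be the variety of isomorphisms from $Q$ onto lines in the twisted spinor variety.
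Then $\Lin(Q,\spin)\sim\Lin(Q,\Pi)\times\A^{11}$ over $K$.
\end{proposition}

\begin{proof}
Geometrically, the lines in $\spin$ correspond to the isotropic $3$-spaces $U_3\subset W$.
Those $U_3$ containing a fixed isotropic plane give all the lines of a $\proj^3\subset\spin$.
Let $\Lambda\subset\proj^{15}$ be a general subspace of codimension $2$, and $W_9\subset W$ a general hyperplane.
Then $U_3\mapsto U_3\cap W_9$ maps the variety of lines in $\spin\cap\Lambda$ birationally to $\OG(2,W_9)$, of dimension $11$.
The inverse intersects the corresponding $\proj^3$ with $\Lambda$.

By (T3) we may replace $\Pi$ by its dual, so we assume that $\Pi$ and the twisted $\proj^{15}$ have the same Brauer class.
We can then choose a general linear projection $\proj^{15}\dashrightarrow\Pi$ over $K$.
It induces $\Lin(Q,\spin)\dashrightarrow\Lin(Q,\Pi)$.
The generic fiber is dense in the variety of lines in $\spin\cap\Lambda$, where $\Lambda$ is the preimage of the generic line.
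Over the function field $K_1$ of $\Lin(Q,\Pi)$ we have $[\Pi]=[Q]$.
So $q$ is defined over $K_1$, with Clifford invariant $[Q]$.
It is hyperbolic over $K_1(Q)$ by Corollary \ref{split} (b), and hence has Witt index $\geq3$ by (T4).
Therefore $\OG(2,W_9)$ has a $K_1$-point, and is rational.
\end{proof}


\section{Proof of Theorem \ref{main}}\label{sec:proof}

For most $e$ the proof of rationality has the following steps.

\begin{enumerate}
\item We start from a stack of free maps for which one Levi torsor is trivial. This is the base in Table \ref{table}.
\item We lift these maps to a flag bundle by a non-constant curve of the kind shown in the table.
\item By Lemma \ref{move} we pass to a component of $\R(\X_5)$, and by Corollary \ref{recognize} we recognize it as $\Hur_e$.
\item We apply the results of \S\ref{sec:stable} to the resulting fibration of $\Hur_e$ over the base.
\end{enumerate}

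\begin{table}[h]
\caption{Bases and curves}\label{table}
\begin{center}
\begin{tabular}{c|c|c|c}
$e$ & $d$ & base & curve\\ \hline
$5d+6$ & $d\geq2$ & $\R_4$ & line in $\spin$\\ \hline
$5d+12$ & $d\geq2$ & $\R_{3,2'}$ & root curve\\ \hline
$5d+18$ & $d=0$, $d\geq2$ & $\R_6$ & Hecke line $\ell_{3'}$\\ \hline
$5d+24$ & $d=0$, $d\geq2$ & $\R_4$ & root curve\\ \hline
$5d+15$ & $d\geq2$ even & $\mathcal{N}$ (\S\ref{ssec:5}) & Hecke line $\ell_{2'}$ at $0$\\ \hline
\end{tabular}
\end{center}
\end{table}

The table covers all $e\geq16$ with $10\nmid e$ except $17,19,23,29$, which are treated in \S\ref{ssec:exceptional}.
Stable rationality is proved in \S\ref{ssec:0}.

When a map has been lifted to $\X_\Omega$, we write $m_i$ for the degree on it of the line bundle of $\alpha_i$.
Thus $\sum a_im_i=0$.
Along a factor of type $A$, the $m_i$ are the increments of the degrees of the successive quotients of the flag.
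A vector bundle representing a projective bundle is only specified up to twist.


\subsection{The case $e\equiv1\;(5)$}\label{ssec:1}

Lift a member of $\R_4$ to $\X_{4,5}$ by a line in $\spin$.
Then $m_5=2$, $m_4=m_6=-1$, and the other $m_i$ vanish.
So $E=\sheaf(1)\oplus\sheaf^{\oplus4}$, and Lemma \ref{move} (iii) applies to $\X_{4,5}\to\X_5$.
These lifts form a stack of dimension $(10d-9)+18$.
Hence $\Hur_{5d+6}$ is birational to the stack over $\R_4$ with fibers $\Lin(Q,\spin)$.
For $d\geq2$, Proposition \ref{lines} gives
\begin{equation*}
\Hur_{5d+6}\sim\mathcal{P}\times\A^{11},
\end{equation*}
which is rational by Lemma \ref{stable basic}.

We will also need the case $d=0$.
Let $\mathcal{P}'\to\mathcal{P}$ be the bundle of rank $7$ in Lemma \ref{stable basic}, and consider $\Hur_6\times_{\R_4}\mathcal{P}'$.
Over the function field of either factor we have $[\Pi]=[Q]$, so that $\Lin(Q,\Pi)$ is rational.
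The fiber product is therefore birational to $\Hur_6\times\A^{14}$ and,
by Proposition \ref{lines}, also to $\mathcal{P}'\times\A^{18}$.
So $\Hur_6$ is stably rational of level $14$.


\subsection{The case $e\equiv2\;(5)$}\label{ssec:2}

The fiber of $\X_{3,5,2'}\to\X_{3,2'}$ is $\OG(2,10)$, with highest root
$\beta=\alpha_4+2\alpha_5+2\alpha_6+\alpha_{4'}+\alpha_{3'}$.
Lift a member of $\R_{3,2'}$ by a root curve.
Then $m_5=1$, $m_3=m_{2'}=-1$, and the other $m_i$ vanish.
So $E=\sheaf(1)^{\oplus2}\oplus\sheaf^{\oplus3}$, and Lemma \ref{move} (iii) applies to $\X_{3,5,2'}\to\X_5$.
The dimension is $(10d-6)+27$, so we obtain $\Hur_{5d+12}$.
The hypotheses of Proposition \ref{root curves} were checked in the proof of Proposition \ref{stable II}.
Hence
\begin{equation*}
\Hur_{5d+12}\sim\R_{3,2'}\times\A^{27},
\end{equation*}
which is rational by Proposition \ref{stable II}.


\subsection{The case $e\equiv3\;(5)$}\label{ssec:3}

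Over $\R_6$, the factors $A_1$ and $A_5$ of $L_6$ give a conic $Q'$ and a twisted form $\Pi'$ of $\proj^5$,
the fibers of $\R_{6,3'}$ and $\R_{5,6}$.
Let $\mathcal{B}\to\R_6$ be the stack with fibers $\Lin(Q,Q')$.
It is open in $\R(\X_{6,3'})$, of dimension $10d+1$, and has $m_{3'}=2$ and $m_6=-1$.
By Lemma \ref{move} (iii) it is also open in $\R(\X_{3'})$.
There the Levi torsor is represented by the bundle
$\mathcal{W}=\sheaf(1)^{\oplus3}\oplus\sheaf^{\oplus6}$, whose quotient $\sheaf^{\oplus6}$ gives $\Pi'$.

Lift to $\X_{5,3'}$ by a general subbundle $\sheaf^{\oplus4}\subset\mathcal{W}$.
This adds $\dim\Gr(4,12)=32$ parameters, and the quotient is $E=\sheaf(1)^{\oplus3}\oplus\sheaf^{\oplus2}$.
For a full flag with degrees $0,0,0,0,1,1,1,0,0$ we have $m_5=1$ and $m_2=-1$.
The relation $\sum a_im_i=0$ gives $m_{3'}=-1$.
So Lemma \ref{move} (iii) applies to $\X_{5,3'}\to\X_5$, and we obtain $\Hur_{5d+18}$.

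Let $\Y\to\mathcal{B}$ be the bundle of projective $3$-planes in $\Pi'$.
Projecting $\sheaf^{\oplus4}$ to $\sheaf^{\oplus6}$ makes $\Hur_{5d+18}$ birationally an affine bundle of rank $24$ over $\Y$.

We claim that $\Y$ is almost free.
Let $A$ be the stabilizer of a general $(Q,f)\in\mathcal{B}$.
The kernel of $A\to\mathrm{Aut}\,Q$ is finite by Proposition \ref{tetra} (2).
The prime divisor of $\X_{3'}$ cuts a general fiber $\proj^4$ of $\X_{5,3'}\to\X_5$ in an $\sym_6$-invariant hypersurface.
This is not a hyperplane, since $V'$ is irreducible, so the divisor has degree $\geq2$ on $\ell_{3'}$.
In $\X_{3'}$ we have $-K\cdot f=10d+20\geq-K\cdot\ell_{3'}$.
Hence $A$ preserves a finite subset of $Q$ with at least two points, and is reductive.
Next, $A$ acts almost freely on the lines in $\Pi'$, because $\mathcal{B}\times_{\R_6}\R_{4,6}$ is almost free.
Indeed, for $d\geq2$ this stack is representable over $\R_4$.
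For $d=0$ it is birational to $\X_{4,6}$, and so is $\Hur_6$ by \S\ref{ssec:1}.
Lemma \ref{duality} now proves the claim.

The lines in the fibers $\Pi'$ over $\R_6$ and the lines in the fibers $\spin$ over $\R_4$ are the same family, parametrized by $\R_{4,6}$.
So by \S\ref{ssec:1}, $\Hur_{5d+6}$ is birational to the stack over $\R_6$ with fibers $\Lin(Q,\Pi')$.
Let $\Y'$ parametrize a point of $\Y$ together with an isomorphism from $Q$ onto a line in its $3$-plane.
It maps to both $\Y$ and $\Hur_{5d+6}$.
Over the function field of either one, $\Pi'$ contains a twisted line or $3$-plane, so $2[\Pi']=0$.
Since $\C^6\otimes\C^3\otimes\C^2$ is a representation of $L_6$, it follows that $[\Pi']=[Q']$.
In both cases this class equals $[Q]$.
The generic fiber of $\Y'\to\Y$ is thus rational by (T3).
That of $\Y'\to\Hur_{5d+6}$ is the product of $\Lin(Q,Q')$ and a twisted $\Gr(2,4)$, and is rational by (T2) and (T3).
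Hence $\Y\times\A^7\sim\Hur_{5d+6}\times\A^7$, and
\begin{equation*}
\Hur_{5d+18}\sim\Y\times\A^{24}\sim\Hur_{5d+6}\times\A^{24}.
\end{equation*}
This is rational by \S\ref{ssec:1}, also for $d=0$.


\subsection{The case $e\equiv4\;(5)$}\label{ssec:4}

The fiber of $\X_{4,4'}\to\X_4$ is $\OG(2,10)$. Lift a member of $\R_4$ by a root curve.
Then $m_{4'}=1$, $m_4=-1$, and the other $m_i$ vanish.
By Lemma \ref{move} (iii) these lifts form an open substack of $\R(\X_{4'})$.
On it the $A_1$-factor of the Levi torsor is trivial,
and the $A_7$-factor is represented by $\mathcal{W}=\sheaf(1)^{\oplus4}\oplus\sheaf^{\oplus4}$.

Lift to $\X_{5,4'}$ by a general subbundle $\sheaf^{\oplus3}\subset\mathcal{W}$.
This adds $\dim\Gr(3,12)=27$ parameters, and the quotient is $E=\sheaf(1)^{\oplus4}\oplus\sheaf$.
For a full flag with degrees $0,0,0,1,1,1,1,0$ we have $m_5=1$ and $m_1=-1$, whence $m_{4'}=-1$.
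So Lemma \ref{move} (iii) applies to $\X_{5,4'}\to\X_5$.
The dimension is $(10d-9)+27+27$, and we obtain $\Hur_{5d+24}$.

The image of $\sheaf^{\oplus3}$ in the quotient $\sheaf^{\oplus4}$ of $\mathcal{W}$ is a point of $\R_{1,4}$.
So $\Hur_{5d+24}$ is birationally an affine bundle of rank $24$ over the stack $\Y$ of root curves over $\R_{1,4}$.
On $\R_{1,4}$ we have $[\Pi]=0$, so Proposition \ref{root curves} applies by Corollary \ref{split} (b).
For $d\geq2$ we get
\begin{equation*}
\Hur_{5d+24}\sim\R_{1,4}\times\A^{51},
\end{equation*}
which is rational by Lemma \ref{stable basic}.

Let $d=0$.
Then $\Y$ is the quotient of the variety of root curves by $\mathrm{O}_3\times\PGL_2$, where $\PGL_2$ acts freely by reparametrization.
The group $\mathrm{O}_3\subset H_4$ acts faithfully on $\spin$, hence on $\proj W$.
A non-scalar endomorphism of $W$ degenerates, modulo scalars, to a nilpotent one of rank one.
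So its invariant subspaces have codimension $\geq4$ in $\Gr(4,W)$.
As $\dim\mathrm{O}_3=3$, the action of $\mathrm{O}_3$ on $\Gr(4,W)$ is almost free, and hence so is $\Y$.
Pull back to $\Y$ the bundle of rank $15$ in Lemma \ref{stable basic}.
By Proposition \ref{root curves}, $\Y\times\A^{15}$ is rational.
So $\Hur_{24}\sim\Y\times\A^{24}$ is rational too.


\subsection{The case $e\equiv5\;(10)$}\label{ssec:5}

Here $d$ is even, and we modify the parahoric structure at $0$. Put
\begin{equation*}
\mathcal{Z}'=\X(\{2',4'\},3',5),\qquad\mathcal{Z}=\X(4',3',5).
\end{equation*}
The fiber of $\mathcal{Z}'\to\X_5$ is a spinor variety of dimension $28$,
and $\mathcal{Z}'\to\mathcal{Z}$ is a $\proj^1$-bundle.
On $\R_5$ the Levi torsor at $0$ is trivial by Proposition \ref{base}.
Let $\mathcal{N}'\subset\R(\mathcal{Z}')$ consist of the constant lifts of the members of $\R_5$,
and let $\mathcal{N}$ be its image in $\R(\mathcal{Z})$.
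The fibers of $\mathcal{N}'\to\mathcal{N}$ are conics $Q'$.

Lift a member of $\mathcal{N}$ to $\mathcal{Z}'$ by an isomorphism $Q\to Q'$.
Then $m_{2'}=2$ and $m_{4'}=-1$ at the point $0$, so Lemma \ref{move} (iii) applies to $\mathcal{Z}'\to\X_5$.
The bundle $\proj E$ stays trivial, and the dimension is $10d+27$.
Thus $\Hur_{5d+15}$ is birational to the stack over $\mathcal{N}$ with fibers $\Lin(Q,Q')$.
For $d=0$ this says that $\mathcal{Z}\sim\Hur_{15}$. In particular $\mathcal{Z}$ is almost free.

\begin{lemma}
For even $d\geq2$, the stack $\mathcal{N}$ is almost free.
\end{lemma}

\begin{proof}
Let $(Q,f)\in\mathcal{N}$ be general.
Since $\mathcal{Z}$ is almost free, the stabilizer of $(Q,f)$ embeds in $\mathrm{Aut}\,Q$,
and $\mathcal{T}=f^*T_{\mathcal{Z}}$ is a coherent sheaf. Its degree is $10d\geq20$.
Regular functions on $\mathcal{Z}$ are constant, as they are on $\X_5$.
So a prime divisor $\mathcal{D}$ of $\mathcal{Z}$ has class $-rK_{\mathcal{Z}}$ for a rational number $r>0$.
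By \eqref{eqn:Hecke degree}, its degrees on the Hecke lines at $0,1,\infty$ are $15r,20r,12r$.
Hence $r\in\Z$, and $f^{-1}(\mathcal{D})$ has at least $20$ points.
In particular the stabilizer is finite.

Suppose that it contains $\gamma\ne1$.
At a general point, $\gamma$ acts trivially on the tangent space $H^0(\mathcal{T})/H^0(T_Q)$.
So its fixed subspace in $H^0(\mathcal{T})$ has codimension $\leq2$.
Torsion of $\mathcal{T}$ occurs exactly where $f$ meets points of $\mathcal{Z}$ with infinite stabilizer.
If there is any, it therefore occurs at all points of some $f^{-1}(\mathcal{D})$.
At most two of these are fixed by $\gamma$, so the codimension is $\geq9$.
Otherwise $\mathcal{T}$ is a sum of $\gamma$-linearized line bundles $\sheaf(n_i)$ with $n_i\geq0$,
and the codimension is $\geq\sum n_i/2\geq10$.
Both are impossible.
\end{proof}

Let $d\geq2$, and let $K$ be the function field of $\mathcal{N}$.
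Since $\det E$ has odd degree $5d+15$, the conic $Q$ splits over the function field of $\Lin(Q,Q')$.
By (T2) and (T3), $[Q]$ is then $0$ or $[Q]+[Q']$ over $K$. So one of the two conics is split.
In either case $\Lin(Q,Q')\sim Q\times Q'\times\A^1$.
Let the superscript $\bullet$ denote the universal conic $Q$ over a stack of maps.
Over the function fields of $\R_5^\bullet$ and $\R_{3,4}^\bullet$ the Levi torsors are trivial, by Corollary \ref{split}.
As $\R_5\sim\Hur_{5d}$ is almost free, we obtain
\begin{equation*}
\Hur_{5d+15}\sim(\mathcal{N}')^\bullet\times\A^1\sim\R_5^\bullet\times\A^{29}
\sim\R_\Omega^\bullet\times\A^9\sim\R_{3,4}^\bullet\times\A^{32}.
\end{equation*}
As in \eqref{eqn:level 12}, $\R_{3,4}^\bullet\times\A^{12}$ is birational to the quotient of $\proj(V_d^{\oplus10})$ by a Borel subgroup of $\PGL_2$.
This is rational, like every linear quotient by a connected solvable group.


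\subsection{The cases $e=17,19,23,29$}\label{ssec:exceptional}

Let $\Gamma$ and $\rho$ be as in \S\ref{ssec:icosa}.
If $e=17$ or $23$, compose $\rho$ with the outer automorphism of $\tilde\Gamma$.
This automorphism preserves the classes of orders $4$ and $6$, and cubes those of order $10$.
On $Q\times\proj^1$ take $M=\sheaf(1,-e)$ and the bundle $\mathcal{E}(M,\rho)$.
Each isotropy element acts on it through a conjugate of the element found in \S\ref{ssec:icosa}, or of its cube in order $5$.
So this bundle is a map $Q\to\X_5$.

Let $P\subset G$ be the parabolic subgroup whose nilradical gives $M^2\oplus(\mathbf{56}\otimes M)$ in \eqref{eqn:adjoint}.
Let $\Y$ be the stack of conics $Q$ with an equivariant $P$-bundle on $Q\times\proj^1$
whose Levi quotient is geometrically the one given by $M$ and $\rho$.
This Levi bundle is rigid, and its automorphism group, including the automorphisms of $Q$, is $\GL_2\times\sym_4$.
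The bundles $M$ and $M^2$ have cohomology only in degree $1$.
So $\Y$ is an affine bundle over
\begin{equation*}
[(V_1\otimes U)/\GL_2\times\sym_4],\qquad U=(\mathbf{56}\otimes V_{e-2})^{\tilde\Gamma}.
\end{equation*}
It is modelled on $V_2\otimes V_{2e-2}^\Gamma$, on which $\sym_4$ acts trivially.

The induced maps $f\colon Q\to\X_5$ are free, since \eqref{eqn:adjoint} twisted by $\sheaf(-1,0)$ has no $H^2$.
The only cohomology of $M^{-1}$ and $M^{-2}$ is $H^1(M^{-2})=V_{2e}$.
It has no $\Gamma$-invariants, because the icosahedral invariants are generated in degrees $12,20,30$,
and $2e$ is not a sum of these numbers.
Hence $\Y\to\R(\X_5)$ is \'etale.
It is an open immersion, because on each curve $Q\times\{x\}$ the $P$-bundle is the Harder--Narasimhan reduction.
As in \S\ref{ssec:icosa}, the roots of $L_5$ have $\Gm$-weights $0,\pm1$, so $f^*E$ is balanced.

The determinant of cohomology of the adjoint bundle along $\proj^1$ is a line bundle on $\X_5$.
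By Riemann--Roch and \eqref{eqn:adjoint}, its degree on $f$ is a non-zero constant times $e$.
Since $\Pic\,\X_5=\Z$, the degree $\Delta\cdot f$ is also proportional to $e$.
For $e=1$ and the original $\rho$, the same construction gives a map to the chart \eqref{eqn:chart} defined by an element of $V_2$,
so $\Delta\cdot f=2$.
Hence $\Delta\cdot f=2e$ in general, and $\Y\sim\Hur_e$ by Corollary \ref{recognize}.

In particular $\Y$ is almost free, so the Klein subgroup of $\sym_4$ acts non-trivially on $U$.
Thus $U$ has a $3$-dimensional irreducible summand $U'$.
The group $\GL_2\times\sym_4$ acts almost freely on $V_1\otimes U'$, with quotient the rational surface $\proj^2/\sym_4$.
Since $\Y$ is a tower of affine bundles over it, $\Hur_e$ is rational.
This completes the proof of the first assertion of Theorem \ref{main}.


\subsection{The cases $e\equiv10,20\;(30)$}\label{ssec:0}

Let $6\mid d$.
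If $e=5d+10$, let $\Y\subset\R(\X_{5,3'})$ be the model of $\Hur_{5d+18}$ in \S\ref{ssec:3}.
If $e=5d+20$, take the model of $\Hur_{5d+24}$ in \S\ref{ssec:4},
and let $\Y\subset\R(\X_{5,4',3'})$ be obtained by choosing a constant line in the subbundle $\sheaf^{\oplus3}$.
In both cases $\Y$ is rational, in the second by (T2).

Now project to $\X_{3'}$.
By the values of the $m_i$ found above, the bundle $\mathcal{W}$ of rank $9$ has a full flag with degrees
\begin{equation*}
0,0,0,0,1,1,1,0,0\qquad\text{or}\qquad1,1,0,0,1,1,1,1,0
\end{equation*}
respectively.
By Lemma \ref{move} (ii), $\Y$ maps smoothly onto an open substack $\mathcal{B}$ of $\R(\X_{3'})$.
In the first case the fibers parametrize the subbundles $\sheaf^{\oplus4}$ of $\mathcal{W}$, and are open in $\Gr(4,12)$.
In the second they parametrize the flags $\sheaf(1)^{\oplus2}\subset\sheaf(1)^{\oplus2}\oplus\sheaf^{\oplus2}$ in $\mathcal{W}$,
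and are open in a $\Gr(2,11)$-bundle over $\Gr(2,6)$.
So $\dim\mathcal{B}$ is $10d+1$ or $10d+21$, that is, $2e-19$.

Since $3\mid d$, the members of $\mathcal{B}$ have trivial Levi torsor at $1$.
Let $\Y'\to\mathcal{B}$ be the $\Gr(4,9)$-bundle of their constant lifts to $\X(2',\{5,3'\},3')$.
The involution of $\proj^1$ that fixes $0$ and exchanges $1$ and $\infty$ identifies this stack with $\X_{5,3'}$.
So $\Y'$ is birationally a $\proj^4$-bundle over a component of $\R(\X_5)$ on which $\proj E$ is trivial.
This component has dimension $2e-3$.
By Corollary \ref{recognize}, $\Y'\sim\Hur_e\times\A^4$, the $\proj^4$-bundle being generically trivial by Corollary \ref{split} (c) and (T2).

Finally consider $\Y\times_{\mathcal{B}}\Y'$.
Over the function field $K$ of either factor, both projective bundles of rank $8$ on $Q$, at $1$ and at $\infty$,
are trivial at the generic point of $Q$, by Corollary \ref{split} (c) and (T1).
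So all the Grassmannians above are split by $K(Q)$, and are rational over $K$ by (T2).
Thus $\Y'$ is stably birational to $\Y$, and $\Hur_e$ is stably rational.
The proof of Theorem \ref{main} is complete.


\end{document}
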